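\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\M{\mathbb{M}}
\def\Hn{\mathcal{H}^{n-1}}
\def\Ln{\mathcal{L}^n}
\def\EE{\mathbf{E}}
\def\E{\mathbf{e}}
\def\ct{\mathfrak{c}}
\def\restr{\mathbin{\llcorner}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ex}{ex}

\title[Damage and incompressible plasticity]{Ductile fracture as a limit of gradient damage coupled with incompressible plasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the model of Alessi, Marigo and Vidoli, gradient damage lowers both the stiffness and the yield stress of an elasto-plastic solid. Its sharp interface limit was known in antiplane shear, where plastic incompressibility plays no role. We determine the $\Gamma$-limit for vector-valued displacements and trace-free plastic strains, in every dimension and with no bound on the displacements. The constraint changes the nature of the cohesive law. Cracks open through sheets of voids, and for an isotropic yield criterion a small opening $t$ costs $\sigma_Y\,t\log(1/t)$ to leading order, where $\sigma_Y$ is the uniaxial yield stress.
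\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Most computations in the variational theory of brittle fracture \cite{FM} use a phase field, and they are justified by $\Gamma$-convergence theorems which originate in \cite{AT}. Metals, however, flow before they break. To account for this, {\sc R. Alessi, J.-J. Marigo} and {\sc S. Vidoli} \cite{AMV1,AMV2} coupled the phase field with perfect plasticity. This paper identifies the fracture energy that their model approximates.

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded open set with Lipschitz boundary. We write $\M$ for the symmetric $n\times n$ matrices and $\M_D$ for the trace-free ones. The strain $\EE u=(\nabla u+\nabla^Tu)/2$ is split into an elastic part and a plastic part $p$, which takes its values in $\M_D$ because plastic flow preserves volume. The phase field $v$ equals $1$ in the sound material and $0$ in the broken material. For $u\in H^1(\Omega;\R^n)$ and $v\in H^1(\Omega;[0,1])$ the energy is
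\begin{multline}\label{approx}
E_\e(u,v):=\inf_{p\in L^2(\Omega;\M_D)}\int_\Omega\big\{(\eta_\e+\alpha(v))\,W_0(\EE u-p)+\kappa(v)H(p)\big\}\,dx\\
+\int_\Omega\Big\{\e|\nabla v|^2+\frac{\psi(v)}{\e}\Big\}\,dx,
\end{multline}
and $E_\e=+\infty$ for all other measurable pairs. The data are as follows.
\begin{itemize}
\item $W_0$ is a positive definite quadratic form on $\M$, and $\eta_\e\ge0$.
\item $H$ is a norm on $\M_D$, extended by $+\infty$ to $\M$. For a shear yield stress $\tau$, the von Mises criterion gives $H(p)=\sqrt2\,\tau|p|$ and the Tresca criterion gives $H(p)=\tau\sum_i|\lambda_i(p)|$, the $\lambda_i$ being the eigenvalues.
\item $\alpha,\kappa:[0,1]\to[0,1]$ are continuous, nondecreasing and positive on $(0,1]$, with $\alpha(1)=\kappa(1)=1$ and $\alpha(0)=0$.
\item $\psi:[0,1]\to[0,\infty)$ is continuous, nonincreasing and vanishes only at $1$.
\end{itemize}
We set $\gamma(s):=4\int_s^1\sqrt\psi$, so that $G_c:=\gamma(0)$ is the toughness.

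In antiplane shear, {\sc G. Dal Maso, G. Orlando} and {\sc R. Toader} \cite{DOT} proved that the model converges to Hencky plasticity in the bulk, with a jump of size $t$ costing
\begin{equation}\label{g0}
g_0(t)=\min\Big\{G_c,\ \min_{0\le s\le1}\big(\tau\kappa(s)\,t+\gamma(s)\big)\Big\}.
\end{equation}
To our knowledge the limit in plane or three-dimensional elasticity has remained unknown. We refer to \cite{DOT2} for related semicontinuity results in $BD$, and to the introduction of \cite{BMMZ} for a recent account. The latter paper proposes a variant in which the stiffness is not degraded, and that variant is studied in scalar settings in \cite{MNVD,BM}. Cohesive energies have also been derived from phase field models without plastic strain, both for scalar maps \cite{CFI1} and for vector-valued ones \cite{CFI2,Col}.

The feature of \eqref{approx} which disappears in antiplane shear is the constraint $\Tr p=0$. Because of it the energy grows linearly in the deviatoric strain but quadratically in $\Div u$, except where $v=0$. The material can slip at any level of damage, but it can only open where it is completely broken. A one-dimensional profile therefore charges $G_c$ for any opening, however small. We will see that this is not the correct value.

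To describe the limit, let $\zeta\in\R^n$ and let $\nu$ be a unit vector. A \emph{pattern} for $(\zeta,\nu)$ is a pair $U\in H^1_{loc}(\R^n;\R^n)$, $V\in\mathrm{Lip}(\R^n;[0,1])$ such that
\begin{itemize}
\item $(U,V)$ is $T$-periodic along some orthonormal basis of $\nu^\perp$, for some $T>0$;
\item for some $R>0$, $(U,V)=(\zeta,1)$ if $x\cdot\nu\ge R$ and $(U,V)=(0,1)$ if $x\cdot\nu\le-R$;
\item $\Div U=0$ a.e.\ in $\{V>0\}$.
\end{itemize}
Let $\mathcal C$ be a period cell, unbounded in the direction $\nu$. The \emph{cost} of the pattern is
\begin{equation}\label{cost}
\frac1{T^{n-1}}\Big(\int_{\mathcal C\cap\{V>0\}}\kappa(V)H(\EE U)\,dx+\int_{\mathcal C}\{|\nabla V|^2+\psi(V)\}\,dx\Big),
\end{equation}
and $g(\zeta,\nu)$ is the infimum of the costs of all patterns. The bulk density is
\[
W(\xi):=\min_{p\in\M_D}\{W_0(\xi-p)+H(p)\}.
\]
The limit is defined on the space $GBD(\Omega)$ of \cite{DM}. A map $u$ in that space has an approximate symmetric gradient $\E(u)$, a jump $[u]$ across a jump set $J_u$ with normal $\nu_u$, and a Cantor part $\mu_u^c$ \cite{DD}. For $u\in BD(\Omega)$ these are the usual objects. Given a Borel set $B\subset\Omega$ we put
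\begin{equation}\label{limit}
F(u;B):=\int_BW(\E(u))\,dx+\int_BH\Big(\frac{d\mu^c_u}{d|\mu^c_u|}\Big)d|\mu^c_u|+\int_{J_u\cap B}g([u],\nu_u)\,d\Hn .
\end{equation}
Finally, $E_0(u,v):=F(u;\Omega)$ if $u\in GBD(\Omega)$ and $v=1$ a.e., and $E_0(u,v):=+\infty$ otherwise.

We prove two theorems.

\begin{theorem}\label{th:main}
Let $n\ge2$ and $\eta_\e=o(\e)$. Then $E_\e$ $\Gamma$-converges to $E_0$ for the convergence in measure. Furthermore, if $\e_k\to0$ and
\[
\sup_k\Big(E_{\e_k}(u_k,v_k)+\int_\Omega\Theta(|u_k|)\,dx\Big)<\infty
\]
for some continuous, increasing and unbounded $\Theta\ge0$, then a subsequence of $(u_k,v_k)$ converges in measure.
\end{theorem}

Let $\rho(t):=t(1+\log(1/t))$ for $0<t\le1$, with $\rho(0):=0$ and $\rho(t):=1$ for $t\ge1$. This function is concave and nondecreasing, hence subadditive. The uniaxial yield stress is
\[
\sigma_Y:=\min\{H(p):\ p\in\M_D,\ p\xi\cdot\xi=1\text{ for some unit vector }\xi\}.
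\]

\begin{theorem}\label{th:law}
The function $g$ is continuous, $g\le G_c$, and for some $C\ge1$
\begin{equation}\label{growth}
\tfrac1C\big(\min\{|\zeta|,1\}+\rho(|\zeta\cdot\nu|)\big)\le g(\zeta,\nu)\le C\big(\min\{|\zeta|,1\}+\rho(|\zeta\cdot\nu|)\big).
\end{equation}
If $H$ is isotropic, that is invariant under conjugation by $O(n)$, then
\begin{equation}\label{sharp}
\lim_{t\downarrow0}\frac{g(t\zeta,\nu)}{t\log(1/t)}=\sigma_Y\,|\zeta\cdot\nu| .
\end{equation}
For the von Mises and Tresca criteria, $g(\zeta,\nu)=g_0(|\zeta|)$ whenever $\zeta\cdot\nu=0$.
\end{theorem}

\begin{remark}
For these two criteria the antiplane law thus survives for sliding cracks, while the law for opening cracks has an infinite slope at the origin. The value in \eqref{sharp} is reached by a periodic sheet of small voids which grow by incompressible flow. The logarithm is that of the hollow sphere in limit analysis \cite{Gur}. Void sheets were used to derive scaling laws for ductile fracture, in a strain gradient model, in \cite{FCO}.
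\end{remark}

\begin{remark}
The upper bound is built on the idea of {\sc A. Chambolle, S. Conti} and {\sc G.A. Francfort} \cite{CCF}, who approximated a brittle energy under a non-interpenetration constraint. One sorts cubes into good and bad ones. In a good cube one removes the small cracks by means of the Korn--Poincar\'e inequality of \cite{CCFkp}, and then one mollifies, an operation which commutes with the divergence. Their estimate of the resulting error is a power of the crack density $\theta$, and it requires superlinear growth. Proposition~\ref{prop:rig} below is a substitute for linear growth, with an error that is a small multiple of $1/|\log\theta|$. The error in the divergence is not controlled in $L^2$, so we turn it into small openings. By \eqref{growth} this loses a factor $|\log\theta|$, which is exactly what can be afforded.
\end{remark}

\begin{remark}
The results are static, and we do not treat boundary conditions. Like the model \eqref{approx}, the limit does not distinguish tension from compression.
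\end{remark}

The paper is arranged as follows. Section~\ref{sec:first} contains the proofs of Theorem~\ref{th:law}, of the lower bound, and of the upper bound for polyhedral cracks. Section~\ref{sec:general} proves Proposition~\ref{prop:rig} and then the upper bound in general. An extension lemma is proved in the Appendix.

Throughout, $Q_r(x):=x+(-r,r)^n$, $Q_r:=Q_r(0)$ and $1^*:=n/(n-1)$. We fix a nonnegative radial mollifier $\phi\in C_c^\infty(B_1)$ and set $\phi_r:=r^{-n}\phi(\cdot/r)$. Multiples of balls and cubes are concentric. A rigid motion is an affine map $a$ with $\EE a=0$. Constants $c,C$ may change from line to line.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A first part of the proof}\label{sec:first}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $F^+(u)$ denote the upper $\Gamma$-limit of $E_\e$ at $(u,1)$. It is lower semicontinuous for the convergence in measure. Besides compactness, Theorem~\ref{th:main} consists of two assertions:
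\begin{itemize}
\item[(i)] if $\e_k\to0$, $(u_k,v_k)\to(u,v)$ in measure and $\sup_kE_{\e_k}(u_k,v_k)<\infty$, then $v=1$, $u\in GBD(\Omega)$ and $F(u;\Omega)\le\liminf_kE_{\e_k}(u_k,v_k)$;
\item[(ii)] $F^+(u)\le F(u;\Omega)$ for every $u\in GBD(\Omega)$.
\end{itemize}

\subsection{Preliminaries and a rigidity estimate}

Let $u\in GBD(\Omega)$. By \cite{DM}, $J_u$ is countably rectifiable, and for each unit vector $\xi$ almost all slices $u^\xi_y(s):=u(y+s\xi)\cdot\xi$, $y\in\xi^\perp$, are locally $BV$. The set $J^1_u:=\{x\in J_u:|[u]|\ge1\}$ has finite $\Hn$ measure. The main result of \cite{DD} provides a bounded $\M$-valued measure
\begin{equation}\label{mu}
\mu_u=\E(u)\Ln+\mu^c_u+[u]\odot\nu_u\,\Hn\restr(J_u\setminus J^1_u)
\end{equation}
such that, for every Borel set $B\subset\Omega\setminus J^1_u$,
\begin{equation}\label{slice}
\mu_u(B)\xi\cdot\xi=\int_{\xi^\perp}Du^\xi_y(\{s:y+s\xi\in B\})\,d\Hn(y).
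\end{equation}
The measure $\mu^c_u$ is singular with respect to $\Ln$ and vanishes on sets that are $\sigma$-finite for $\Hn$. As for any disintegration, \eqref{slice} also holds between the total variations. If $u\in BD$, then $\mu_u=\EE u$ outside $J^1_u$.

We use the Hausdorff content $\ct(S):=\inf\sum_ir_i^{n-1}$, the infimum being over countable covers of $S$ by open balls of radii $r_i$. One has $\ct\le C\Hn$, and the two have the same null sets. The boxing inequality \cite{Gus}, with the coarea formula and a cut-off, gives
\begin{equation}\label{box}
\ct(\{f>1\}\cap B_s(y))\le C\int_{B_{2s}(y)}\big(|\nabla f|+f/s\big)\,dx
\end{equation}
for Lipschitz $f\ge0$. The same holds for two concentric cubes of fixed ratio.

If $Q$ is a cube and $w\in BD(Q)$, then $\|w-a\|_{L^{1^*}(Q)}\le C|\EE w|(Q)$ for some rigid motion $a$ \cite{Tem}. An affine map is controlled on $Q$ by its values on any subset that fills a fixed fraction of $Q$. Consequently, if $|\EE w_k|(Q)\le M$ and $w_k\chi_{Q\setminus A_k}\to0$ in measure, where $|A_k|\le\beta\le|Q|/2$, then
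\begin{equation}\label{KS}
\limsup_k\|w_k\|_{L^{1^*}(Q)}\le CM,\qquad\limsup_k\|w_k\|_{L^1(Q)}\le C\beta^{1/n}M .
\end{equation}
We shall also apply this to constant sequences.

Two more classical facts are needed. On a box $D$, Bogovski\u\i's operator \cite{Bog} is a linear right inverse of the divergence, bounded from the mean-free functions of $L^q(D)$ to $W^{1,q}_0(D;\R^n)$ for all $1<q<\infty$. The centered maximal operator $\mathcal M$ preserves Lipschitz functions and satisfies $\|\nabla\mathcal Mf\|_{L^2}\le C\|\nabla f\|_{L^2}$ for $f\in H^1(\R^n)$ \cite{Kin}.

The next lemma fills holes of small content. It is proved in the Appendix, and we use it freely after translation and scaling.

\begin{lemma}\label{lem:ext}
There is $t_0=t_0(n)>0$ with the following property. Let $u\in GBD(Q_4)$, let $S$ be a Borel set with $J^1_u\subset S\subset Q_4$, and let $G\subset\R^n$ be a closed set which meets $Q_4$. Assume that
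\begin{equation}\label{thin}
\ct(S\cap B_s(y))\le t_0s^{n-1}\qquad\text{for all }y\in G,\ s>0 .
\end{equation}
Then there is $w\in BD(Q_3)$, equal to $u$ a.e.\ in $G\cap Q_3$, such that for every open set $\omega\supset\R^n\setminus G$
\begin{equation}\label{ext}
|\EE w|(\omega\cap Q_k)\le C\,|\mu_u|(\omega\cap Q_{k+1}\setminus S),\qquad k=1,3 .
\end{equation}
If moreover $\R^n\setminus G\subset\bigcup_i5B_i$, for balls $B_i$ whose radii satisfy $\sum_ir_i^{n-1}<\infty$, then $\EE w=\mu_u$ on $Q_3\setminus\bigcup_i6B_i$.
\end{lemma}

We fix a dimensional constant $t_*>0$, sufficiently small compared with $t_0$. For a finite positive measure $m$ on $\R^n$ we define the closed set
\[
G(m):=\{y:\ m(B_s(y))\le t_*s^{n-1}\text{ for all }s>0\}.
\]
Vitali's lemma yields disjoint open balls $B_i$, of radii $r_i$, such that
\begin{equation}\label{vitali}
m(B_i)>t_*r_i^{n-1},\qquad\R^n\setminus G(m)\subset\bigcup_i5B_i\subset\omega(m):=\bigcup_i6B_i .
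\end{equation}
In particular $\sum_ir_i^{n-1}\le m(\R^n)/t_*$ and $|\omega(m)|\le Cm(\R^n)^{n/(n-1)}$.

Our main tool is the following estimate. Its proof, in Subsection~\ref{sec:rig}, uses only the facts stated so far.

\begin{proposition}\label{prop:rig}
There are $\theta_0,C>0$, depending only on $n$, such that the following holds. Let $u\in GBD(Q_{4r})$, and let $S$ be a Borel set with $J^1_u\subset S\subset Q_{4r}$ and $\ct(S)\le\theta r^{n-1}$, where $0<\theta\le\theta_0$. Put $\mu:=\mu_u\restr(Q_{4r}\setminus S)$. Then there are an open set $\omega\supset S$ and a map $w\in BD(Q_r)$ such that
\[
|\omega|\le C\theta^{1/2}r^n,\qquad w=u\ \text{ a.e.\ in }Q_r\setminus\omega,\qquad\EE w=\mu\ \text{ on }Q_r\setminus\omega,
\]
and
\begin{equation}\label{rig}
|\EE w|(Q_r\cap\omega)\le\frac C{|\log\theta|}\Big(|\mu|(Q_{4r})-|\mu(Q_{4r})|+\frac{|\mu|(Q_{4r})}{|\log\theta|}\Big).
\end{equation}
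\end{proposition}

\subsection{The cohesive law and the proof of Theorem~\ref{th:law}}

We first show that a sequence which approximates a flat jump can be turned into a pattern.

\begin{lemma}\label{lem:per}
Let $B:=B_{2n}$, $\e_k\to0$, $u_k\in H^1(B;\R^n)$ and $v_k\in\mathrm{Lip}(B;[0,1])$. Write $\EE u_k=e_k+p_k$ with $p_k\in L^2(B;\M_D)$. Assume that $u_k\to\zeta\chi_{\{x\cdot\nu>0\}}$ in measure, that $\int_B\alpha(v_k)|e_k|^2dx\to0$, and that for every compact $K\subset B$
\[
\limsup_k\int_K\Big\{\kappa(v_k)H(p_k)+\e_k|\nabla v_k|^2+\frac{\psi(v_k)}{\e_k}\Big\}dx\le\bar g\,\Hn(K\cap\nu^\perp),
\]
where $\bar g<\infty$. Then $g(\zeta,\nu)\le\bar g$.
\end{lemma}

\begin{proof}
Choose coordinates with $x_n=x\cdot\nu$ and fix $h,s\in(0,1/4)$. Let
\[
D:=(-1,1)^{n-1}\times(-3h,3h),\qquad\Sigma:=\{x\in\overline D:\ h\le|x_n|\le2h\}.
\]
Let $\bar u$ be a smooth function of $x_n$ which equals $\zeta\chi_{\{x_n>0\}}$ for $|x_n|\ge h/4$. We call $\int_D\{\e_k|\nabla v|^2+\psi(v)/\e_k\}$ the damage energy of $v$. It is subadditive when one takes minima.

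\emph{Step 1: strong convergence in $\Sigma$ outside a small set.} Take a cut-off $\varphi\in C_c^\infty(B\cap\{|x_n|>h/2\})$ equal to $1$ near $\Sigma$, and set $f_k:=\varphi\,(3/4-v_k)^+$. The energy vanishes in the limit on the support of $\varphi$, so
\begin{equation}\label{fk}
\e_k\int|\nabla f_k|^2dx+\frac{|\{f_k>0\}|}{\e_k}\to0,\qquad\text{whence}\qquad\int|\nabla f_k|\,dx\to0 .
\end{equation}
Let $m_k:=|\nabla f_k|\Ln$ and $G_k:=G(m_k)\cap\{\mathcal Mf_k\le t_*\}$. Then $G_k$ is closed and $|\R^n\setminus G_k|\to0$. By \eqref{box}, the sets $\{f_k>1/4\}$ and $G_k$ satisfy \eqref{thin}.

Cover $\Sigma$ by finitely many cubes $Q_r(x)$ with $Q_{4r}(x)\subset\{\varphi=1\}$. In each of them apply Lemma~\ref{lem:ext} with $G=G_k$ and $S=\{v_k<1/2\}\cap Q_{4r}(x)$. The $L^1$ norm of $\EE u_k$ on $Q_{4r}(x)\setminus S$ tends to $0$. Hence \eqref{ext}, with $\omega=\R^n$, and \eqref{KS} give
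\begin{equation}\label{strong}
(u_k-\bar u)\chi_{G_k}\to0\quad\text{in }L^{1^*}(\Sigma).
\end{equation}

\emph{Step 2: the phase field.} Let $B_i$ be the balls \eqref{vitali} for $m_k$. They are finite in number, because $m_k$ has bounded density and compact support. The Cauchy--Schwarz inequality gives $r_i^{n-2}\le C\int_{B_i}|\nabla f_k|^2$. So, by \eqref{fk},
\begin{equation}\label{balls}
\sum_i\big(r_i^{n-1}+\e_kr_i^{n-2}\big)\to0 .
\end{equation}
In particular the balls $5B_i$ lie in $\{|x_n|>h/4\}$ for large $k$. Let $v_k'$ be the minimum of the following Lipschitz functions.
\begin{itemize}
\item $T_s(v_k)$, where $T_s$ is continuous, zero on $[0,s]$, affine on $[s,\sqrt s]$ and the identity on $[\sqrt s,1]$. It is at most $v_k$. Its damage energy is at most that of $v_k$ times $K_s:=\max\{(1-\sqrt s)^{-2},\psi(0)/\psi(\sqrt s)\}$.
\item $\min\{1,(2-2\mathcal Mf_k/t_*)^+\}$. Its damage energy is at most $C\int\{\e_k|\nabla f_k|^2+f_k^2/\e_k\}$, which tends to $0$.
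\item For each $i$, $\min\{1,(\dist(\cdot,\partial(5B_i))/l_i-1)^+\}$ with $l_i:=\min\{\e_k,r_i\}$. Its damage energy is at most $C(r_i^{n-1}+\e_kr_i^{n-2})$.
\item $\min\{1,(d/\e_k-1)^+\}$, where $d$ is the distance to the lateral boundary of $D$. Its damage energy is at most $Ch$.
\end{itemize}
In $D$ we set $\tilde v_k:=\max\{v'_k,(|x_n|/h-2)^+\}$. Since $\psi$ is nonincreasing, this adds at most $C\e_k/h$ to the damage energy.

\emph{Step 3: the displacement.} Let
\[
A_k:=\{x\in D:\ |x_n|<2h,\ v'_k>0\}\setminus\bigcup_i5B_i\ \subset\ G_k\cap\{v_k>s\}.
\]
Take a cut-off $\beta(x_n)$ equal to $1$ for $|x_n|\le h$ and to $0$ for $|x_n|\ge2h$. The map $y_k:=\bar u+\beta(u_k-\bar u)$ satisfies
\[
\EE y_k=\beta p_k+R_k,\qquad R_k:=\beta e_k+\beta'(u_k-\bar u)\odot\nu .
\]
By \eqref{strong}, and because $1^*\le2$, we have $R_k\chi_{A_k}\to0$ in $L^{1^*}$. Let $D':=(-2,2)^{n-1}\times(-2h,2h)$. We add to $-\chi_{A_k}\Tr R_k$ a constant on $D'\setminus D$ to make it mean-free, and we apply Bogovski\u\i's operator. This gives $z_k\in H^1_0(D';\R^n)$ with $\Div z_k=-\Tr R_k$ in $A_k$ and $\|\nabla z_k\|_{L^1}\to0$.

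The set $A_k$ is at positive distance from the balls $5B_i$ and from the lateral boundary of $D$. Let $\vartheta_k$ be a Lipschitz function equal to $1$ on $A_k$ and to $0$ on those sets, and put
\[
\tilde u_k:=\bar u+\vartheta_k(y_k+z_k-\bar u).
\]
A point where $\tilde v_k>0$ lies in $\{|x_n|\ge2h\}$, in some $5B_i$, or in $A_k$. On the first two sets $\EE\tilde u_k=0$. On $A_k$, $\EE\tilde u_k=\beta p_k+(R_k+\EE z_k)$ is the sum of two trace-free terms.

The pair $(\tilde u_k,\tilde v_k)$ depends only on $x_n$ on the lateral boundary of $D$. It equals $(\zeta,1)$ on the top face and $(0,1)$ on the bottom face. After extension, $(\tilde u_k,\tilde v_k)(\e_k\,\cdot)$ is therefore a pattern of period $2/\e_k$. Its cost is at most $K_s\bar g+Ch+o(1)$. We let $k\to\infty$, and then $h,s\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:law}]
\emph{Step 1: subadditivity.} Take patterns for $(\zeta,\nu)$ and $(\zeta',\nu)$, translated so that their transition layers are disjoint. Let $U$ be the sum of their displacements and $V$ the minimum of their phase fields. Lemma~\ref{lem:per} applies to $(u_k,v_k)=(U,V)(k\,\cdot)$, with $\e_k=1/k$ and $p_k=\chi_{\{v_k>0\}}\EE u_k$. It shows that $g(\zeta+\zeta',\nu)\le g(\zeta,\nu)+g(\zeta',\nu)$.

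\emph{Step 2: upper bounds.} Consider first functions of $x_n=x\cdot\nu$ alone. Let $V=s$ on a short interval, across which $U$ goes linearly from $0$ to $\zeta$. On both sides let $V$ return to $1$ along an almost optimal Modica--Mortola profile. We obtain
\begin{equation}\label{oned}
g\le G_c,\qquad g(\zeta,\nu)\le\kappa(s)H(\zeta\odot\nu)+\gamma(s)\quad\text{if }\zeta\cdot\nu=0,\ s\in[0,1].
\end{equation}

We now build a sheet of voids. Bogovski\u\i's operator provides $U_0\in H^1_{loc}$, $1$-periodic in $x_1,\dots,x_{n-1}$, equal to $0$ for $x_n\le-1$ and to $\nu$ for $x_n\ge1$, with $\Div U_0=\phi_{1/2}$ in $(-\frac12,\frac12)^{n-1}\times\R$. For $T\ge4$ let
\[
Y(x):=\frac{x}{s_n|x|^n}\int_{B_{|x|}}(\phi_1-\phi_{T/2})\,dy,\qquad s_n:=\Hn(\partial B_1).
\]
This smooth field vanishes outside $B_{T/2}$, and $\Div Y=\phi_1-\phi_{T/2}$. With $\xi=x/|x|$,
\[
\EE Y=\frac{I-n\,\xi\otimes\xi}{s_n|x|^n}+O(T^{-n})\qquad\text{for }1<|x|<T/2 .
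\]
In the cell $(-\frac T2,\frac T2)^{n-1}\times\R$ we set
\[
U:=t\big(U_0(\cdot/T)+T^{n-1}Y\big),\qquad V:=\min\{1,(|x|-1)^+\}.
\]
Then $\Div U=tT^{n-1}\phi_1$ vanishes where $V>0$, so this is a pattern for $(t\nu,\nu)$. Its cost is at most $|t|(\bar H\log T+C)+CT^{1-n}$, where $\bar H$ is the mean of $H(n\,\xi\otimes\xi-I)$ over the unit sphere. The choice $T^{n-1}=4^{n-1}/|t|$ gives
\begin{equation}\label{sheet}
g(t\nu,\nu)\le\frac{\bar H}{n-1}\,|t|\log\frac1{|t|}+C|t|\qquad\text{for }0<|t|\le1 .
\end{equation}
Step 1, \eqref{oned} and \eqref{sheet} prove the upper bound in \eqref{growth}. In particular $g(\zeta,\nu)\le C\rho(|\zeta|)$, so $|g(\zeta,\nu)-g(\zeta',\nu)|\le C\rho(|\zeta-\zeta'|)$. Rotating a pattern shows that $g(P\zeta,P\nu)\le(1+C|P-I|)g(\zeta,\nu)$ for $P\in SO(n)$. Hence $g$ is continuous.

Suppose that $H$ is isotropic, and let $(p,\xi)$ realize $\sigma_Y$. The average of $p$ over the orthogonal maps which fix $\xi$ is $(n\,\xi\otimes\xi-I)/(n-1)$. By convexity it is again a minimizer, so $\bar H=(n-1)\sigma_Y$. This gives the upper bound in \eqref{sharp}.

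\emph{Step 3: a lower bound by slicing.} Let $(U,V)$ be a pattern and $\kappa_0:=\kappa\chi_{(0,1]}$. Let $\xi$ be a unit vector with $\xi\cdot\nu\ne0$. On almost every line of direction $\xi$, the function $U\cdot\xi$ varies by at least $|\zeta\cdot\xi|$, while $V$ goes from $1$ to its minimum $s$ and back. For $a,b\ge0$ it follows that
\begin{multline}\label{lines}
\frac1{T^{n-1}}\int_{\mathcal C}\big\{a\kappa_0(V)|\EE U\xi\cdot\xi|+b|\partial_\xi\gamma(V)|\big\}dx\\
\ge|\xi\cdot\nu|\inf_{0\le s\le1}\big\{a\kappa_0(s)|\zeta\cdot\xi|+2b\gamma(s)\big\}.
\end{multline}
We also have $|\nabla V|^2+\psi(V)\ge\frac12|\nabla\gamma(V)|$. Choosing $\xi$ with $|\xi\cdot\nu|\ge\frac12$ and $|\zeta\cdot\xi|\ge\frac12|\zeta|$, we find $g\ge c\min\{|\zeta|,1\}$.

If $\zeta\ne0$ and $\zeta\cdot\nu=0$, the vectors $\xi_\pm:=(\nu\pm\zeta/|\zeta|)/\sqrt2$ are orthonormal. For the von Mises and Tresca criteria, $H(p)\ge\tau\sum_\pm|p\xi_\pm\cdot\xi_\pm|$ and $H(\zeta\odot\nu)=\tau|\zeta|$. We add the inequalities \eqref{lines} for $\xi_\pm$, with $a=\tau$ and $b=1/(2\sqrt2)$, and get $g\ge g_0(|\zeta|)$. The reverse inequality is \eqref{oned}.

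\emph{Step 4: the logarithmic lower bound.} Let $0<|\zeta|<M$ and consider
\[
X:=\beta(|U|)\,U,\qquad\beta(r):=\log^+\frac M{\max\{r,|\zeta|\}} .
\]
Then $|X|\le M$ and $r|\beta'(r)|\le1$. The point is that the derivative of $|U|$ along $U$ involves only the symmetric gradient: $|U|\,U\cdot\nabla|U|=\EE U\,U\cdot U$. Almost everywhere in $\{V>0\}$, where $\Div U=0$, we thus have
\[
|\Div X|\le\max_{|\xi|=1}|\EE U\xi\cdot\xi|\le H(\EE U)/\sigma_Y .
\]
Fix $s\in(0,1)$. Let $\vartheta$ be continuous, zero on $[0,s]$, equal to $\kappa(s)$ on $[\frac{1+s}2,1]$ and affine in between. Then $\vartheta\le\kappa_0$ and $|\nabla\vartheta(V)|\le C_s(|\nabla V|^2+\psi(V))$. Integrating $\Div(\vartheta(V)X)$ over $\mathcal C$ gives
\begin{multline*}
T^{n-1}\kappa(s)|\zeta\cdot\nu|\log\frac M{|\zeta|}\\
\le\frac1{\sigma_Y}\int_{\mathcal C\cap\{V>0\}}\kappa(V)H(\EE U)\,dx+C_sM\int_{\mathcal C}\{|\nabla V|^2+\psi(V)\}\,dx .
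\end{multline*}
With $M=M_s:=1/(C_s\sigma_Y)$ this becomes
\[
g(\zeta,\nu)\ge\kappa(s)\,\sigma_Y|\zeta\cdot\nu|\log(M_s/|\zeta|),
\]
which is trivially true for $|\zeta|\ge M_s$ as well. Since $s$ is arbitrary, \eqref{sharp} follows. Finally, for $0<|\zeta|\le1$ we have $\rho(|\zeta\cdot\nu|)\le|\zeta\cdot\nu|\log(M_{1/2}/|\zeta|)+C|\zeta|$. Together with Step 3 this proves the lower bound in \eqref{growth}.
\end{proof}

\subsection{Compactness and the liminf inequality (i)}

Let $E_{\e_k}(u_k,v_k)$ be bounded. Then $\int_\Omega\psi(v_k)\to0$, so $v_k\to1$ in measure. Choose $p_k$ optimal in \eqref{approx} up to $1/k$. By strong approximation in $H^1$ we may assume that $u_k$ and $v_k$ are Lipschitz. Let $e_k:=\EE u_k-p_k$, and let $\Lambda_k$ be the measure whose density is the sum of the two integrands in \eqref{approx}. Note that
\begin{equation}\label{MM}
|\nabla\gamma(v_k)|\,\Ln\le2\Lambda_k .
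\end{equation}

By the coarea formula there are $s_k\in(\frac14,\frac12)$ such that the sets $\{v_k>s_k\}$ have bounded perimeters. The maps $\hat u_k:=u_k\chi_{\{v_k>s_k\}}\in SBD(\Omega)$ then satisfy
\[
\sup_k\Big(\int_\Omega|\E(\hat u_k)|\,dx+\Hn(J_{\hat u_k})\Big)<\infty .
\]
By \cite[Theorem 11.1]{DM}, if $\int_\Omega\Theta(|\hat u_k|)$ is also bounded, a subsequence converges a.e.\ to an element of $GBD(\Omega)$. This proves the compactness. A sequence which converges in measure satisfies such a bound for a suitable $\Theta$, so in (i) we have $u\in GBD(\Omega)$.

We pass to a subsequence along which the liminf in (i) is a limit and $\Lambda_k\rightharpoonup\Lambda$ weakly$^*$ in $\Omega$. We prove that $\Lambda\ge F(u;\cdot)$ by the blow-up method of \cite{FoMu}.

\smallskip
\emph{The jump part.} Let $\bar g$ be the density of $\Lambda$ with respect to $\Hn\restr J_u$. By rectifiability, for $\Hn$-a.e.\ $x\in J_u$ the measures $r^{1-n}\Lambda(x+r\,\cdot)$ converge to $\bar g(x)\Hn\restr\nu_u(x)^\perp$ as $r\to0$, and $\bar g(x)<\infty$. For such $x$ consider
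\[
u_k(x+r\,\cdot)-u^-(x),\qquad v_k(x+r\,\cdot),\qquad r\,e_k(x+r\,\cdot),\qquad r\,p_k(x+r\,\cdot),
\]
with the parameter $\e_k/r$. The plastic and damage energies are multiplied by $r^{1-n}$ in this scaling, and the elastic energy by $r^{2-n}$. A diagonal sequence therefore satisfies the assumptions of Lemma~\ref{lem:per}. Hence $\Lambda\ge g([u],\nu_u)\Hn\restr J_u$.

\smallskip
\emph{The diffuse part.} Let $\lambda:=\Ln\restr\Omega+\Lambda+|\mu_u|+\Hn\restr J^1_u$ and
\[
Z:=\{x\in\Omega\setminus J_u:\ \lambda(B_r(x))=o(r^{n-1})\text{ as }r\to0\}.
\]
The set $\Omega\setminus Z$ is $\sigma$-finite for $\Hn$ \cite[Theorem 2.56]{AFP}, hence negligible for $\Ln+|\mu^c_u|$. Moreover $Z$ is covered by the closed sets
\[
Z_j:=\{y:\ \lambda(B_s(y))\le7^{1-n}t_*s^{n-1}\text{ for all }s<1/j\}.
\]
Fix $x\in Z$ which is a $\lambda$-density point of some $Z_j$, and a Lebesgue point for the densities of $\Ln$, $\Lambda$ and $\mu_u$ with respect to $\lambda$. This holds for $\lambda$-a.e.\ $x\in Z$. We take $x=0$. Since $\lambda\ge\Ln$ near $0$, there is a sequence of radii $r\to0$ with $\lambda(Q_{8r})\le C\lambda(Q_{r/2})$. All the $o(\cdot)$ below refer to that sequence.

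First we replace $u$ by a $BD$ map. Let $S:=J^1_u\cap Q_{4r}$ and $m:=\Hn\restr S$. Then $|\omega(m)|=o(r^n)$. If $y\in6B_i$, then $\lambda(B_{7r_i}(y))\ge m(B_i)>t_*r_i^{n-1}$, so $\omega(m)$ misses $Z_j$ for small $r$. Lemma~\ref{lem:ext} with $G=G(m)$ gives $w\in BD(Q_r)$, equal to $u$ outside $\omega(m)$, with
\begin{equation}\label{wu}
|\EE w-\mu_u|(Q_r)\le C\lambda(Q_{4r}\setminus Z_j)=o(\lambda(Q_r)).
\end{equation}

Next we replace $u_k$. Fix $s\in(0,1)$ and let $S_k:=\{v_k<s\}\cap Q_{4r}$. By \eqref{MM} and \eqref{box}, applied to $\gamma(v_k)/\gamma(s)$, we have for large $k$
\[
\ct(S_k)\le C_s\lambda(Q_{8r}),\qquad\text{and also}\qquad\int_{Q_{4r}\setminus S_k}|\EE u_k|\,dx\le C_s\lambda(Q_{8r}).
\]
We apply Proposition~\ref{prop:rig} with $\theta=C_s\lambda(Q_{8r})/r^{n-1}=o(1)$. It gives $\omega_k\supset S_k$ and $w_k$ such that, uniformly for large $k$,
\[
|\omega_k|=o(r^n),\qquad|\EE w_k|(Q_r\cap\omega_k)=o(\lambda(Q_r)).
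\]
Outside $\omega_k\cup\omega(m)$ we have $w_k-w=u_k-u$. So \eqref{KS} yields
\begin{equation}\label{wkw}
\limsup_k\|w_k-w\|_{L^1(Q_r)}=o(r\lambda(Q_r)).
\end{equation}

Let $\mathbb K:=\{\sigma\in\M:\ \sigma:p\le H(p)\text{ for all }p\in\M_D\}$, and let $W_0^*$ be the convex conjugate of $W_0$. For $\sigma\in\mathbb K$ we have $\sigma:\EE u_k\le W_0^*(\sigma)+W_0(e_k)+H(p_k)$. Take a cut-off $\varphi\in C_c^\infty(Q_r)$ equal to $1$ on $Q_{r/2}$, with $|\nabla\varphi|\le C/r$. Since $v_k\ge s$ on $Q_r\setminus\omega_k$,
\[
\int\varphi\,\sigma:d\EE w_k\le W_0^*(\sigma)\int\varphi\,dx+\frac1{\min\{\alpha(s),\kappa(s)\}}\int\varphi\,d\Lambda_k+o(\lambda(Q_r)).
\]
Let $k\to\infty$. By \eqref{wkw}, an integration by parts and \eqref{wu}, the same inequality holds with $\mu_u$ and $\Lambda$ in place of $\EE w_k$ and $\Lambda_k$. We divide it by $\int\varphi\,d\lambda$, let $r\to0$ and then $s\to1$. This shows that
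\[
\frac{d\Lambda}{d\lambda}\ge\sup_{\sigma\in\mathbb K}\Big\{\sigma:\frac{d\mu_u}{d\lambda}-W_0^*(\sigma)\frac{d\Ln}{d\lambda}\Big\}\qquad\lambda\text{-a.e.\ in }Z .
\]
By convex duality, $W(\xi)=\sup_{\mathbb K}\{\sigma:\xi-W_0^*(\sigma)\}$ and $H(\xi)=\sup_{\mathbb K}\sigma:\xi$ for all $\xi\in\M$. Hence $\Lambda\ge F(u;\cdot)$ on $Z$, and in particular $\Tr\mu^c_u=0$. Since $Z\cap J_u=\emptyset$, assertion (i) is proved.

\subsection{The limsup inequality (ii) when the crack is polyhedral}

We call a map $w:\R^n\to\R^n$ \emph{polyhedral} if it is Lipschitz on each of the cells cut out by some finite family of hyperplanes.

\begin{lemma}\label{lem:poly}
If $w$ is polyhedral, then $F^+(w)\le F(w;\overline\Omega)$.
\end{lemma}

\begin{proof}
Fix $\ell>0$. Subdivide the faces of the cells into convex polytopes of diameter at most $\ell$, and let $P_j$ be those, finite in number, whose closure meets $\overline\Omega$. Let $\nu_j$ be the normal to $P_j$, $x_j\in P_j$ and $\zeta_j:=[w](x_j)$. With $(\mathsf e_l)$ the canonical basis and $K$ a Lipschitz constant for $[w]$ on each face,
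\[
[w]=\sum_{l=0}^nc_{jl}\,\zeta_{jl}\ \text{ on }P_j,\qquad\zeta_{j0}:=\zeta_j,\quad\zeta_{jl}:=K\ell\,\mathsf e_l\ \ (l\ge1),
\]
where the $c_{jl}$ are Lipschitz and $|c_{jl}|\le1$. We extend them as constants along $\nu_j$. Choose patterns $(U_{jl},V_{jl})$ for $(\zeta_{jl},\nu_j)$ that are optimal up to $\ell$, with a common $R$. On the prism $\{x+s\nu_j:x\in P_j,\ |s|<R\e\}$ set
\[
y_{jl}:=c_{jl}\Big(U_{jl}\Big(\frac{x-x_j}\e\Big)-\zeta_{jl}\chi_{\{(x-x_j)\cdot\nu_j>0\}}\Big),\qquad v_{jl}:=V_{jl}\Big(\frac{x-x_j}\e\Big),
\]
and elsewhere set $y_{jl}:=0$, $v_{jl}:=1$.

Let $d$ be the distance to the union of the relative boundaries of the $P_j$. In $\Omega$, the functions $w+\sum y_{jl}$ and $v_{jl}$ jump only inside $\{d\le R\e\}$. With $\vartheta_i:=\min\{1,(d/\e-R-i)^+\}$, the pair
\[
u_\e:=\vartheta_1\Big(w+\sum y_{jl}\Big),\qquad v_\e:=\min\Big\{\vartheta_2,\ \min_{j,l}v_{jl}\Big\}
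\]
is therefore in $H^1(\Omega)$, and it converges in measure to $(w,1)$.

Write $\E(w)=e+p$ with $W(\E(w))=W_0(e)+H(p)$. On $\{v_\e=0\}$ we take no plastic strain. Since $\int_\Omega|\EE u_\e|^2=O(1/\e)$, the elastic energy there is $O(\eta_\e/\e)$. On $\{v_\e>0\}$ we have $\vartheta_1=1$, and we take
\[
p_\e:=p+\sum\frac{c_{jl}}\e(\EE U_{jl})\Big(\frac{x-x_j}\e\Big),
\]
each term being restricted to its prism. This field is trace-free because all the $v_{jl}$ are positive there. The elastic strain differs from $e$ by terms containing $\nabla c_{jl}$, whose $L^2$ norms are $O(\sqrt\e)$. The damage energy of $\vartheta_2$ is $O(\e)$. Using $\kappa(v_\e)\le\kappa(v_{jl})$, the triangle inequality for $H$ and periodicity, we get
\[
\limsup_{\e\to0}E_\e(u_\e,v_\e)\le\int_\Omega W(\E(w))\,dx+\sum_j\Hn(P_j)\big(g(\zeta_j,\nu_j)+C\rho(K\ell)+C\ell\big).
\]
Since $g$ is continuous, the right-hand side tends to $F(w;\overline\Omega)$ as $\ell\to0$.
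\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The limsup inequality for a general displacement}\label{sec:general}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

It remains to approximate in energy an arbitrary $u$ by polyhedral maps. Mollification alone fails. The measure $[u]\cdot\nu_u\,\Hn\restr J_u$ may be carried by a dense family of tiny cracks, and its mollification, although small in $L^1$ away from the main crack, may be large in $L^2$. We remove these cracks in the good cubes before mollifying, as in \cite{CCF}. What is left of the divergence is then moved onto the faces of the cubes.

\subsection{Proof of the rigidity estimate}\label{sec:rig}

We prove Proposition~\ref{prop:rig}, with $r=1$ by scaling. Let $M:=|\mu|(Q_4)$. We enlarge $S$ about $|\log\theta|$ times, and we fill the hole at a stage where the last layer added carries little strain.

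Let $\omega_0\supset S$ be a countable union of open balls whose radii satisfy $\sum r_i^{n-1}\le2\theta$. Given $\omega_{j-1}=\bigcup_iB_{r_i}(x_i)$, we define
\[
m_j:=\sum_ir_i^{n-1}\delta_{x_i},\qquad G_j:=G(m_j),\qquad\omega_j:=\omega(m_j).
\]
If $y\in G_j$, then $|y-x_i|\ge2r_i$ for all $i$, because $2^{n-1}t_*<1$. Thus $\omega_{j-1}\subset\R^n\setminus G_j\subset\omega_j$. Moreover, a ball $B_{r_i}(x_i)$ which meets $B_s(y)$ has its center in $B_{2s}(y)$. Hence
\[
\ct(\omega_{j-1}\cap B_s(y))\le m_j(B_{2s}(y))\le t_0s^{n-1}.
\]
At each step $\sum r_i^{n-1}$ is multiplied by at most $6^{n-1}/t_*$. If $\theta_0$ is small, there is therefore an integer $N\ge c|\log\theta|$ such that $|\omega_{3N}|\le C\theta^{1/2}\le1$.

For $1\le j\le3N$ we apply Lemma~\ref{lem:ext} to $\omega_{j-1}\cap Q_4$ and $G_j$. With $L_j:=\omega_j\setminus\omega_{j-1}$, we get $w_j\in BD(Q_3)$ such that $w_j=u$ and $\EE w_j=\mu$ outside $\omega_j$, and
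\begin{equation}\label{layer}
|\EE w_j|(\omega_j\cap Q_k)\le C|\mu|(L_j\cap Q_{k+1}),\qquad k=1,3 .
\end{equation}
The layers $L_j$ are disjoint. So we can find $i\in[1,N]$ and $l\in(2N,3N]$ with $|\mu|(L_i)\le M/N$ and $|\mu|(L_l)\le M/N$. The map $w_i-w_l$ vanishes outside $\omega_l$, and \eqref{KS} gives
\[
\|w_i-w_l\|_{L^1(Q_3)}\le C\theta^{1/(2n)}M\le CM/N .
\]
On $Q_3$ we also have
\[
\EE(w_i-w_l)=\mu\restr(\omega_l\setminus\omega_i)+\EE w_i\restr\omega_i-\EE w_l\restr\omega_l .
\]
Choose $\sigma\in\M$ with $|\sigma|=1$ and $\sigma:\mu(Q_4)=|\mu(Q_4)|$. We test the last identity with $\varphi\sigma$, where $\varphi\in C_c^\infty(Q_3;[0,1])$ equals $1$ on $Q_2$. By \eqref{layer},
\[
\int_{\omega_l\setminus\omega_i}\varphi\,\sigma:d\mu\le CM/N .
\]
The measure $|\mu|-\sigma:\mu$ is nonnegative and has mass $M-|\mu(Q_4)|$. Therefore
\[
|\mu|(Q_2\cap\omega_l\setminus\omega_i)\le M-|\mu(Q_4)|+CM/N .
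\]
The set $\omega_l\setminus\omega_i$ contains the $N$ layers $L_j$ with $N<j\le2N$. For one of them,
\[
|\mu|(Q_2\cap L_j)\le\frac1N\big(M-|\mu(Q_4)|+CM/N\big).
\]
By \eqref{layer} with $k=1$, the set $\omega:=\omega_j$ and the map $w:=w_j$ satisfy \eqref{rig}.\qed

\subsection{Good and bad cubes}

The following approximation is sharp for the diffuse part of the energy and loses a constant factor on the jump part.

\begin{proposition}\label{prop:cubes}
Let $O\subset\subset O'$ be bounded open sets and let $u\in GBD(O')$ satisfy $F(u;O')<\infty$. There are polyhedral maps $w_\delta$ which converge to $u$ in measure in $O$ and satisfy
\[
\limsup_{\delta\to0}F(w_\delta;O)\le F(u;O')+C\,F(u;J_u),
\]
where $C$ does not depend on $u$, $O$ or $O'$.
\end{proposition}

\begin{proof}
On $O'$ let $\lambda:=\Ln+F(u;\cdot)$ and $\lambda_J:=\lambda\restr J_u$. By \eqref{growth}, $|\mu_u|\le C\lambda$. Put $t:=[u]\cdot\nu_u$. We split $\E(u)$ optimally in the definition of $W$ and recall that $\Tr\mu^c_u=0$. Then \eqref{mu} becomes
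\[
\mu_u=e\,\Ln+p+\tfrac1n\,t\,I\,\Hn\restr(J_u\setminus J^1_u),
\]
where $p$ is an $\M_D$-valued measure and
\begin{equation}\label{split}
\int_{O'}W_0(e)\,dx+H(p)(O')\le F(u;O')+C\lambda_J(O').
\end{equation}
Here $H(p)$ is the measure $H(dp/d|p|)\,|p|$. We also introduce the excess
\[
\ex(B):=|\mu_u|(B)-|\mu_u(B)|=\min_{|\sigma|\le1}\big(|\mu_u|-\sigma:\mu_u\big)(B).
\]
The second expression shows that it is nondecreasing in $B$.

\emph{Step 1: the cubes.} We consider the cells $q$ of the lattice $\delta\Z^n$ whose closure meets $O$, and their vertices $z$. For small $\delta$ the cubes $Q^*_z:=Q_{8\delta}(z)$ lie in $O'$, and they have bounded overlap. Let
\[
d_z:=\lambda(Q^*_z)/\delta^{n-1}.
\]
We call $z$ \emph{good} if $d_z\le d_0$ and \emph{bad} otherwise, where $d_0$ is a small constant. A cell is good if all its vertices are good, and bad otherwise. Set $L_z:=|\log d_z|$ for good $z$ and $L_z:=1$ for bad $z$. All errors will be bounded in terms of
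\[
y_z:=\ex(Q^*_z)+\lambda_J(Q^*_z)+\lambda(Q^*_z)/L_z .
\]
We claim that
\begin{equation}\label{sumy}
\limsup_{\delta\to0}\sum_zy_z\le C\lambda_J(O').
\end{equation}
Indeed, let $\sigma\in C_c(O';\M)$ with $|\sigma|\le1$, and use $\sigma(z)$ as a competitor in $\ex(Q^*_z)$. This gives
\[
\limsup_{\delta\to0}\sum_z\ex(Q^*_z)\le C\Big(|\mu_u|(O')-\int\sigma:d\mu_u\Big),
\]
and the right-hand side can be made arbitrarily small. Next, the function $\sum_zL_z^{-1}\chi_{Q^*_z}$ is bounded by $C$. It tends to $0$ at each $x$ such that $\lambda(B_r(x))=o(r^{n-1})$. The other points form a set which is $\sigma$-finite for $\Hn$, hence negligible for $\lambda-\lambda_J$. Dominated convergence proves \eqref{sumy}.

\emph{Step 2: removing the cracks near a good vertex.} For good $z$ let
\[
S_z:=Q^*_z\cap\big(J^1_u\cup\{x\in J_u:|t|>\sqrt{d_z}\}\big).
\]
By \eqref{growth}, $g([u],\nu_u)\ge c\sqrt{d_z}$ on $S_z$, so $\ct(S_z)\le C\sqrt{d_z}\,\delta^{n-1}$. If $d_0$ is small, Proposition~\ref{prop:rig} applies with $r=2\delta$ and $\theta=C\sqrt{d_z}$, and $|\log\theta|\ge L_z/4$. It gives $\omega_z\supset S_z$ and $w_z\in BD(Q_{2\delta}(z))$ with $|\omega_z|\le Cd_z^{1/4}\delta^n$ and
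\begin{gather*}
\EE w_z=e\,\Ln+p\restr\omega_z^c+R_z,\\
R_z:=\EE w_z\restr\omega_z-e\,\Ln\restr\omega_z+\tfrac1n\,t\,I\,\Hn\restr(J_u\setminus\omega_z).
\end{gather*}
We estimate the three terms of $R_z$ on $Q_{2\delta}(z)$.
\begin{itemize}
\item The first has mass at most $Cy_z/L_z$, by \eqref{rig} and the monotonicity of the excess.
\item The second has mass at most $|\omega_z|^{1/2}\|e\|_{L^2(Q^*_z)}\le Cd_z^{1/8}\lambda(Q^*_z)$, since $\delta^n\le\lambda(Q^*_z)$.
\item In the third $|t|\le\sqrt{d_z}$, so $|t|\le2\rho(|t|)/L_z$. By the lower bound in \eqref{growth}, its mass is at most $C\lambda_J(Q^*_z)/L_z$.
\end{itemize}
Altogether,
\begin{equation}\label{Rz}
|R_z|(Q_{2\delta}(z))\le Cy_z/L_z .
\end{equation}

Let $z,z'$ be vertices of a good cell $q$, with $d_{z'}\le d_z$. The maps $w_z$ and $w_{z'}$ are defined in $3q$, and they agree there outside $\omega_z\cup\omega_{z'}$. By \eqref{KS},
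\begin{equation}\label{neigh}
\delta^{-1}\|w_z-w_{z'}\|_{L^1(3q)}\le Cd_z^{1/(4n)}\lambda(Q^*_z)\le Cy_z/L_z .
\end{equation}

\emph{Step 3: mollification and correction of the divergence.} Let $(\varphi_z)$ be a smooth partition of unity with $\varphi_z$ supported in $Q_\delta(z)$ and $\delta|\nabla\varphi_z|+\delta^2|\nabla^2\varphi_z|\le C$. Fix a good cell $q=z^0+(0,\delta)^n$. In this step all sums run over its vertices. In $q$, the map $\hat w:=\sum\varphi_z\,(w_z*\phi_\delta)$ satisfies
\begin{gather*}
\EE\hat w=e*\phi_\delta+\sum\varphi_z\,\big((p\restr\omega_z^c)*\phi_\delta\big)+R,\\
R:=\sum\varphi_z\,(R_z*\phi_\delta)+\sum\nabla\varphi_z\odot\big((w_z-w_{z^0})*\phi_\delta\big).
\end{gather*}
We cancel the trace of $R$ with the field
\[
b(x):=-\mathsf e_1\int_{z^0_1}^{x_1}\Tr R(s,x_2,\dots,x_n)\,ds .
\]
Then $R+\EE b$ is trace-free, and \eqref{Rz}, \eqref{neigh} give
\begin{equation}\label{Rb}
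\sup_q\big(|R|+\delta|\nabla R|+|\nabla b|+\delta^{-1}|b|\big)\le C\delta^{-n}\sum y_z/L_z .
\end{equation}
We define $w_\delta:=\hat w+b$ in each good cell and $w_\delta:=0$ elsewhere. This map is polyhedral.

\emph{Step 4: the energy.} In a good cell, the definition of $W$ and Jensen's inequality give
\[
W(\EE w_\delta)\le W_0(e)*\phi_\delta+H(p)*\phi_\delta+C(|R|+|\nabla b|).
\]
By \eqref{Rb}, the bulk energy of $w_\delta$ in $O$ exceeds the left-hand side of \eqref{split} by at most $C\sum_zy_z$.

On a face between two good cells only $b$ jumps. By \eqref{growth}, \eqref{Rb} and the subadditivity of $\rho$, these faces cost at most
\[
C\sum_{z\text{ good}}\delta^{n-1}\rho\Big(\frac{y_z}{L_z\delta^{n-1}}\Big).
\]
The argument of $\rho$ is at least $d_z/L_z^2$, and $\log(L_z^2/d_z)\le3L_z$. So the logarithm in $\rho$ is absorbed by the factor $1/L_z$, and each term is at most $Cy_z$.

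Each face of a bad cell costs at most $G_c\delta^{n-1}$, and $\delta^{n-1}\le y_z/d_0$ for a bad vertex $z$. We have proved that
\[
F(w_\delta;O)\le F(u;O')+C\lambda_J(O')+C\sum_zy_z,
\]
and \eqref{sumy} gives the energy estimate.

\emph{Step 5: convergence.} The bad cells have total volume $O(\delta)$. By H\"older's inequality, $\sum_z|\omega_z|\le C\sum_zd_z^{1/4}\delta^n=O(\delta^{1/4})$. Convolution with $\phi_\delta$ preserves rigid motions, so in a good cell
\[
\|w_z*\phi_\delta-w_z\|_{L^1(q)}\le C\delta|\EE w_z|(3q)\le C\delta\lambda(Q^*_z).
\]
With \eqref{Rb}, this shows that $w_\delta-\sum_z\varphi_zw_z$ has $L^1$ norm $O(\delta)$ on the union of the good cells. There, $\sum_z\varphi_zw_z=u$ outside $\bigcup_z\omega_z$. Hence $w_\delta\to u$ in measure in $O$.
\end{proof}

\subsection{End of the proof}

We first recover the correct constant on the jump set, assuming that $u$ is defined beyond $\overline\Omega$. Let $\Omega\subset\subset\Omega''\subset\subset\Omega'$ be bounded open sets, and let $u\in GBD(\Omega')$ have finite energy. We claim that
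\begin{equation}\label{inner}
F^+(u)\le F(u;\Omega').
\end{equation}

Fix $\beta\in(0,1/2)$ and let $\lambda_J:=F(u;\cdot)\restr J_u$. For $x\in J_u$ write $g_x:=g([u](x),\nu_u(x))>0$. Let $u_x$ be the map equal to $u^\pm(x)$ on the two sides of the tangent plane at $x$. For $\lambda_J$-a.e.\ $x$, every closed cube $Q$ centered at $x$, with a face normal to $\nu_u(x)$ and with small enough side $\ell\le1$, satisfies
\begin{gather*}
g_x\ell^{n-1}\le(1+\beta)\lambda_J(Q),\qquad\lambda_J(Q\setminus(1-\beta)Q)\le n\beta\lambda_J(Q),\\
\int_Q\rho(|u-u_x|)\,dy\le\beta^2g_x\ell^n .
\end{gather*}
By Morse's covering theorem \cite[Theorem 1.147]{FL}, finitely many disjoint such cubes $Q^i\subset\Omega'$ cover all of $\lambda_J$ up to a mass $\beta$. Call their centers $x_i$ and their sides $\ell_i$. We apply Proposition~\ref{prop:cubes} with
\[
O':=\Omega'\setminus\bigcup_i(1-\beta)Q^i,\qquad O:=\Omega''\setminus\bigcup_i(1-\beta/2)Q^i .
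\]
Note that $\lambda_J(O')\le\beta+n\beta\lambda_J(\Omega')$. Along a subsequence, $w_\delta\to u$ a.e.\ in $O$. By Fubini's theorem there are $t_i\in(1-\beta/2,1)$ such that $w_\delta\to u$ at $\Hn$-a.e.\ point of $\Omega''\cap\partial(t_iQ^i)$, the $w_\delta$ are continuous at $\Hn$-a.e.\ point of that surface, and
\[
\int_{\partial(t_iQ^i)}\rho(|u-u_{x_i}|)\,d\Hn\le C\beta g_{x_i}\ell_i^{n-1}.
\]
Let $w'_\delta$ be equal to $u_{x_i}$ in $t_iQ^i$ and to $w_\delta$ elsewhere. It is polyhedral. Since $g(\zeta,\nu)\le C\rho(|\zeta|)$, dominated convergence on the surfaces $\partial(t_iQ^i)$ gives
\begin{align*}
\limsup_{\delta\to0}F(w'_\delta;\Omega'')&\le F(u;\Omega'\setminus J_u)+C\lambda_J(O')+(1+C\beta)\sum_ig_{x_i}\ell_i^{n-1}\\
&\le F(u;\Omega')+C\beta(1+\lambda_J(\Omega')).
\end{align*}
In addition, $\limsup_\delta\int_{\Omega}\rho(|w'_\delta-u|)\,dx\le2\beta^2\lambda_J(\Omega')$. We let $\beta\to0$. Lemma~\ref{lem:poly} and the lower semicontinuity of $F^+$ then prove \eqref{inner}.

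\smallskip
Finally, let $u\in GBD(\Omega)$ with $F(u;\Omega)<\infty$. We extend $u$ by local translations, which we join along flat cuts. Since $\partial\Omega$ is Lipschitz, there is a grid of small cubes $P_i$ and vectors $b_i$ such that
\[
(\overline{3P_i}\cap\overline\Omega)+hb_i\subset\Omega\qquad\text{for all small }h>0 .
\]
Let $h\to0$ along a sequence for which $u(\cdot+hb_i)\to u$ a.e.\ in $3P_i\cap\Omega$, for all $i$. We shift the grid slightly, keeping the same $b_i$, and call $\Sigma$ the union of its faces. For almost every shift:
\begin{itemize}
\item $F(u;\Sigma\cap\Omega)=0$ and $\Hn(\Sigma\cap\partial\Omega)=0$;
\item at $\Hn$-a.e.\ point of $\partial P_i\cap\Omega$, the maps $u(\cdot+hb_i)$ are approximately continuous and converge to $u$.
\end{itemize}
Choose bounded open sets $\Omega_h\supset\overline\Omega$ so close to $\overline\Omega$ that $(P_i\cap\Omega_h)+hb_i\subset\subset\Omega$ for all $i$ and $\Hn(\Sigma\cap\Omega_h\setminus\Omega)\le h$. Define $u_h:=u(\cdot+hb_i)$ in $P_i\cap\Omega_h$. The slices of $u_h$ are those of the translates of $u$, with additional jumps on $\Sigma$ only, so $u_h\in GBD(\Omega_h)$. Moreover,
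\[
F(u_h;\Omega_h)\le\sum_iF\big(u;(P_i+hb_i)\cap\Omega\big)+C\int_{\Sigma\cap\Omega}\rho(|[u_h]|)\,d\Hn+G_ch .
\]
As $h\to0$, the sum tends to $F(u;\Omega)$ and the integral tends to $0$. Since $u_h\to u$ a.e.\ in $\Omega$, \eqref{inner} gives
\[
F^+(u)\le\liminf_hF^+(u_h)\le F(u;\Omega).
\]
This is (ii), and Theorem~\ref{th:main} is proved.

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Extension across a set of small content}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We prove Lemma~\ref{lem:ext}. Replacements of this kind are known for superlinear growth \cite{CCI,CCS}. The starting point is the Korn--Poincar\'e inequality of \cite{CCFkp}; see \cite{CC} for a version in $GBD$. We need it for an arbitrary set of small content, so we recall the argument.

\begin{lemma}\label{lem:KP}
Let $Q$ be a cube of side $\ell$, let $u\in GBD(Q)$, and let $S$ be a Borel set with $J^1_u\subset S\subset Q$ and $\ct(S)\le\theta\ell^{n-1}$, $\theta>0$. There are a rigid motion $a$ and a set $N\subset Q$ such that
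\[
|N|\le C\theta\ell^n,\qquad\int_{Q\setminus N}|u-a|\,dx\le C\ell\,|\mu_u|(Q\setminus S).
\]
\end{lemma}

\begin{proof}
We may assume that $\ell=1$, and that $\theta$ is small, since otherwise $N=Q$ will do. Let $M:=|\mu_u|(Q\setminus S)$. Cover $S$ by open balls with $\sum r_i^{n-1}\le2\theta$. A pair $(x,y)\in Q\times Q$ is \emph{blocked} if the segment $[x,y]$ meets one of these balls. Put $\Delta(x,y):=|(u(x)-u(y))\cdot(x-y)|$ for unblocked pairs and $\Delta:=0$ for blocked ones. We integrate first over the lines of a given direction, and then over directions. This shows that the blocked pairs have measure at most $C\theta$ and, by \eqref{slice}, that $\iint\Delta\le CM$.

Fix $n+1$ small balls in $Q$, centered at the vertices of a nondegenerate simplex. By Chebyshev's inequality we can choose one point $y_i$ in each of them so that:
\begin{itemize}
\item no pair $(y_i,y_j)$, $i\ne j$, is blocked, and $\Delta(y_i,y_j)\le CM$;
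\item $\int_Q\Delta(x,y_i)\,dx\le CM$ for all $i$;
\item the set $N$ of points $x$ for which some pair $(x,y_i)$ is blocked has measure at most $C\theta$.
\end{itemize}
By the first property, the affine interpolant of $u$ at the $y_i$ has a symmetric gradient of size at most $CM$. So there is a rigid motion $a$ with $|u(y_i)-a(y_i)|\le CM$ for all $i$. For $x\notin N$ it follows that
\[
|(u(x)-a(x))\cdot(x-y_i)|\le\Delta(x,y_i)+CM .
\]
The vectors $y_i-y_0$ form a uniformly nondegenerate basis. Hence $|u(x)-a(x)|\le C\sum_i\Delta(x,y_i)+CM$, and we integrate over $Q\setminus N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ext}]
Let $m:=|\mu_u|\restr(Q_4\setminus S)$ and $K:=1000n$, and let $\delta$ be a small dyadic number. Consider the dyadic cubes $q$ of side $\ell_q\ge\delta$ such that either $\ell_q=\delta$ or $K\ell_q\le\dist(q,G)$, and keep the maximal ones. They partition $\R^n$, and by maximality
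\[
\dist(q,G)\le(2K+2\sqrt n)\ell_q .
\]
It follows that $\ell_{q'}\le2\ell_q$ whenever $2q$ meets $2q'$. Since $G$ meets $Q_4$, the cubes which meet $Q_4$ have side at most $1/100$.

Call $q'$ a neighbor of $q$ if $\frac32q'$ meets $q$, and let $q^+$ be the union of the cubes $2q'$ over all neighbors. The sets $q^+$ have bounded overlap. If $q$ meets $Q_k$, $k\in\{1,3\}$, then $q^+\subset Q_{k+1}$. If $\ell_q>\delta$, then $q^+\cap G=\emptyset$.

Each $2q$ lies in a ball of radius $C\ell_q$ centered on $G$, so $\ct(S\cap2q)\le Ct_0\ell_q^{n-1}$ by \eqref{thin}. When $2q\subset Q_4$, let $a_q$ and $N_q$ be given by Lemma~\ref{lem:KP} in $2q$. Let $q$ meet $Q_3$ and let $q'$ be a neighbor. If $t_0$ is small, the set $(2q\cap2q')\setminus(N_q\cup N_{q'})$ has measure at least $c\ell_q^n$. Therefore
\[
\|a_q-a_{q'}\|_{L^\infty(q)}\le C\ell_q^{1-n}m(q^+).
\]
Let $(\varphi_q)$ be a smooth partition of unity subordinate to the cubes $\frac32q$, with $|\nabla\varphi_q|\le C/\ell_q$. In $Q_3$ set $w_\delta:=\sum_q\varphi_qa_q$. On $q$ we have $\EE w_\delta=\sum_{q'}\nabla\varphi_{q'}\odot(a_{q'}-a_q)$, so
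\begin{equation}\label{whit}
\int_{q\cap Q_3}|\EE w_\delta|\,dx\le Cm(q^+).
\end{equation}

We let $\delta\to0$. At a point outside $G$, $w_\delta$ is eventually independent of $\delta$. Almost every $x\in G\cap Q_3$ is a point of approximate continuity of $u$ at which $m(B_r(x))=O(r^n)$. For such $x$, the cubes with $\varphi_q(x)\ne0$ have side $\delta$. By Lemma~\ref{lem:KP}, $|a_q-u(x)|=o(1)$ on half of $2q$, hence on all of $2q$. So $w_\delta(x)\to u(x)$. Thus $w_\delta$ converges a.e.\ in $Q_3$ to a map $w$ which equals $u$ a.e.\ in $G$. By \eqref{whit} and the Korn--Sobolev inequality, the convergence holds in $L^1(Q_3)$ and $w\in BD(Q_3)$.

Let $A\subset\subset\omega\cap Q_k$ be open. For small $\delta$, every cube $q$ which meets $A$ satisfies $q^+\subset\omega\cap Q_{k+1}$, because either $\ell_q=\delta$ or $q^+\cap G=\emptyset$. We sum \eqref{whit} over these cubes, pass to the limit and take the supremum over $A$. This proves \eqref{ext}.

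For the last assertion, we cover $S\cap G$ by balls centered on $G$ and use \eqref{thin}. This gives $\ct(S\cap G)\le2^{n-1}t_0\,\ct(S\cap G)$, so $\Hn(J^1_u\cap G)=0$. Now fix a unit vector $\xi$. Since $\sum_ir_i^{n-1}<\infty$, almost every line of direction $\xi$ meets only finitely many of the closed balls $\overline{5B_i}$. On almost every such line, the slices of $w$ and $u$ agree a.e.\ on the open set left by these balls, and so do their derivatives. By \eqref{slice} and the slicing formula in $BD$, the measures $\EE w\,\xi\cdot\xi$ and $\mu_u\xi\cdot\xi$ coincide on $Q_3\setminus\bigcup_i6B_i$. As $\xi$ is arbitrary, the lemma is proved.
\end{proof}

\end{document}
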